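# Conditional Dichotomy of Promise CSPs with Low-Sensitivity Polymorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brakensiek, Guruswami and Sandeep showed that, under the Rich 2-to-1 Conjecture, a Boolean Promise CSP (PCSP) with monotone polymorphisms is either in P or NP-hard. Under the same conjecture, we prove a dichotomy over arbitrary finite domains with no monotonicity assumption. We only require that the $n$-ary polymorphisms have average sensitivity $O(n/(\log n)^c)$ for some $c>0$, slightly below the trivial bound $n$.

This gives dichotomies for unate polymorphisms, for polynomial threshold polymorphisms of any fixed degree, and for ordered PCSPs over every finite domain. The dividing line is the expected largest noisy influence of a polymorphism under a random product distribution. If this can be arbitrarily small, a singleton semidefinite relaxation solves the problem, unconditionally. Otherwise the problem is NP-hard, assuming the conjecture. The algorithm does not use symmetric polymorphisms, and we give a tractable problem in our class that the BLP+Affine algorithm does not solve.

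## 1 Introduction

In a Promise Constraint Satisfaction Problem, each constraint has a strong and a weak version. One must distinguish instances whose strong constraints are satisfiable from instances whose weak constraints are not [AGH17, BG21]. When the two versions coincide, the problem is in P or NP-hard, by Schaefer's theorem on the Boolean domain [Sch78] and by the theorems of Bulatov and Zhuk in general [Bul17, Zhu20]. Whether PCSPs have such a dichotomy is open, even on the Boolean domain.

The complexity of a PCSP is determined by its polymorphisms [BG21, BBKO21]. The guiding belief is that a PCSP is hard when each polymorphism has a few important coordinates, and easy otherwise. This has been confirmed in several Boolean families, each with its own notion of importance: symmetric predicates [FKOS19], linear threshold polymorphisms [BK24], and polynomial threshold polymorphisms with nonnegative coefficients [Mic25].

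Our starting point is the dichotomy for monotone Boolean polymorphisms [BGS23]. It measures importance by the Shapley value and assumes the Rich 2-to-1 Conjecture of Braverman, Khot and Minzer [BKM21]. Michno [Mic25] and Banakh and Michno [BM26] went on to study unate and polynomial threshold polymorphisms. They obtained conditional hardness when every polymorphism has an influential coordinate, and [BM26] gives an algorithm for unate polymorphisms with a sharp threshold. These results stop short of a dichotomy for either family.

We show that all these analytic results need from the polymorphisms is low sensitivity. For $f:A^n\to B$ and a distribution $\mu$ on $A$, the *average sensitivity* $\mathrm{as}_\mu(f)$ is the sum over $i$ of the probability that resampling coordinate $i$ of $x\sim\mu^n$ changes $f(x)$. Let $\Psi(f)$ be the expected largest noisy influence of a coordinate of $f$ when $\mu$ itself is random (Definition 2.2).

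**Theorem 1.1.** *Let $\Gamma$ be a PCSP template over finite domains. Suppose there are $C,c>0$ such that $\mathrm{as}_\mu(f)\le Cn/(\log n)^c$ for every $\mu$ and every polymorphism $f$ of arity $n\ge2$.*

1. *If $\inf_{f\in\mathrm{Pol}(\Gamma)}\Psi(f)=0$, then $\mathrm{PCSP}(\Gamma)$ is in P.*
2. *Otherwise, assuming the Rich 2-to-1 Conjecture, $\mathrm{PCSP}(\Gamma)$ is NP-hard.*

*If the bound is only $o(n)$, uniformly in $f$ and $\mu$, then part 2 still holds, and in part 1 the problem is decided by the exact singleton SDP relaxation.*

The rate is used only to show that polynomially many bits of precision suffice for the SDP. Well-known sensitivity bounds give the following.

**Corollary 1.2.** *Assuming the Rich 2-to-1 Conjecture, $\mathrm{PCSP}(\Gamma)$ is in P or NP-hard in each of these cases.*

1. *$\Gamma$ is Boolean and its polymorphisms are unate.*
2. *The domains are arbitrary, and each polymorphism is determined by the signs of boundedly many bounded-degree real polynomials in the indicators $\mathbf 1[x_i=a]$.*
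3. *The domains are arbitrary, and $\Gamma$ contains a pair $(\le_A,\le_B)$, where $\le_A$ is a linear order and $\le_B$ is a partial order.*

The Boolean case of item 3 is the dichotomy of [BGS23]. The Boolean case of item 2 includes all polynomial threshold functions of a fixed degree.

Our algorithm also bears on a conjecture suggested in [BG19], that block-transitive polymorphisms suffice for tractability. It proves this for all templates of low sensitivity (Corollary 3.3).

**Algorithm overview.** The algorithm of [BGS23] finds large symmetric minors, and such minors need not exist in our class (Theorem 5.2). Instead we round a semidefinite program by evaluating a low-influence polymorphism on Gaussians. This idea comes from Raghavendra [Rag08]; see also [BR16], and see [BGS23b] for SDPs applied to PCSPs.

The rounding needs the polymorphism to be close to a low-degree polynomial under the marginals of the SDP solution. Low sensitivity does not give this, as recursive majority shows. We prove that it does hold under *most* marginals, with a degree bound independent of the arity. The proof combines the random grouping of coordinates from Peres's argument [Per04] with random group weights. A singleton version of the SDP, in the spirit of [CŽ23], then lets us randomize the marginals of all variables at once.

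**Hardness overview.** We use the reduction of [BGS23], which needs influence to survive a random 2-to-1 minor. Results of this kind appear in [BKM21, BKLM21, Mic25, BM26]. We give a short direct proof for all finite domains. Noisy influence is a first-order correlation of an auxiliary function. After conditioning on letter counts, this correlation is preserved exactly in expectation.

**What is not proved.** We do not obtain a dichotomy for all Boolean PCSPs. Polymorphisms that count, such as parity, have linear sensitivity and lie outside our class. We also do not remove the conjecture. The recently announced hardness of 4-to-1 and 2-to-1 games with perfect completeness [FMW26, Ope26] does not assert richness, which our reduction uses.

**Organization.** Section 2 has the definitions. Sections 3 and 4 prove the two parts of Theorem 1.1. Section 5 proves Corollary 1.2 and gives the example without symmetric polymorphisms.

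## 2 Preliminaries

**Notations.** We write $[n]=\{1,\dots,n\}$, and $\Delta(S)$ for the simplex of distributions on a finite set $S$. If $\mu$ is uniform in $\Delta(S)$, then each $\mu(a)$ satisfies
$$\Pr[\mu(a)<\beta]\le(|S|-1)\beta\qquad(0<\beta\le1).\tag{1}$$

**PCSPs and polymorphisms.** A *template* $\Gamma$ over finite domains $A,B$ is a finite set of pairs $(R,R')$, where $R$ is a relation on $A$ and $R'$ is a relation of the same arity on $B$. We require that some map $A\to B$ sends each $R$ into its $R'$. Throughout, $q=|A|$ and $k$ is the largest arity.

An instance of $\mathrm{PCSP}(\Gamma)$ is a set of constraints, each applying one pair to a tuple of variables. We must accept if some assignment in $A$ satisfies all the strong relations $R$. We must reject if no assignment in $B$ satisfies all the weak relations $R'$.

A *polymorphism* is a function $f:A^n\to B$ that, for every pair $(R,R')$, maps any $n$ tuples of $R$ coordinatewise to a tuple of $R'$. For $\pi:[n]\to[m]$, the *minor* $f^\pi$ is given by $f^\pi(y)=f(y\circ\pi)$. The set $\mathrm{Pol}(\Gamma)$ of polymorphisms is closed under minors.

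**Sensitivity and influence.** Given $f:A^n\to B$, let $F(x)\in\mathbb R^B$ be the indicator vector of $f(x)$. Let $F=\sum_{T\subseteq[n]}F_T$ be its Efron–Stein decomposition under $\mu^n$ [O'D14, Chapter 8], so that $\sum_T\|F_T\|^2=1$. If $x\sim\mu^n$ and $x'$ is obtained by resampling the coordinates outside $U$, then
$$\Pr[f(x)=f(x')]=\sum_{T\subseteq U}\|F_T\|^2.\tag{2}$$
We write $W^{>d}_\mu(f)=\sum_{|T|>d}\|F_T\|^2$.

**Definition 2.1** (Sensitivity of a template). Let $\sigma(n)$ be the supremum of $\mathrm{as}_\mu(f)/n$ over all $\mu\in\Delta(A)$ and all $n$-ary $f\in\mathrm{Pol}(\Gamma)$.

**Definition 2.2** (Influence). The *noisy influence* of coordinate $i$ is
$$\mathrm{Inf}_{\mu,i}(f)=\sum_{T\ni i}2^{1-|T|}\|F_T\|^2 .$$
Choose a nonempty $S\subseteq A$ uniformly, then choose $\mu$ uniformly in $\Delta(S)$, and put
$$\Psi(f)=\mathbb E_\mu\Big[\max_i\mathrm{Inf}_{\mu,i}(f)\Big].$$

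Since $t2^{1-t}\le1$ for every integer $t\ge0$, we have $\sum_i\mathrm{Inf}_{\mu,i}(f)\le1$. By (2), $\mathrm{Inf}_{\mu,i}(f)$ is at most the probability that resampling coordinate $i$ changes $f$.

We use the invariance principle of [MOO10] in the vector-valued Lipschitz form of Isaksson and Mossel [IM12].

**Theorem 2.3** (Invariance principle). *For all $\alpha,\delta>0$ and $d,m\in\mathbb N$ there is $\tau>0$ with the following property. Let $X_1,\dots,X_n$ be i.i.d. mean-zero random vectors, each of whose values has probability at least $\alpha$. Let $Y_1,\dots,Y_n$ be independent centered Gaussian vectors with the same covariance. Let $P$ be an $\mathbb R^m$-valued polynomial of degree at most $d$ that is affine in each of the $n$ blocks of variables. Suppose every component $P_j$ satisfies $\mathrm{Var}\,P_j(X)\le1$ and $\mathbb E\,\mathrm{Var}_{X_i}P_j(X)\le\tau$ for all $i$. Then every 1-Lipschitz $\psi:\mathbb R^m\to\mathbb R$ satisfies*
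$$|\mathbb E\psi(P(X))-\mathbb E\psi(P(Y))|\le\delta.$$

## 3 Algorithm when influences are small

### 3.1 Low-degree concentration under a random distribution

Put
$$\theta(N)=4(q+q^2)\,\sigma(N)^{1/(2q+1)}+q/N .$$
The bound in the next lemma does not depend on the arity of $f$.

**Lemma 3.1.** *Let $S\subseteq A$ be nonempty and let $\mu$ be uniform in $\Delta(S)$. For every $N>q$ and every $f\in\mathrm{Pol}(\Gamma)$,*
$$\mathbb E_\mu\big[W_\mu^{>N^2}(f)\big]\le\theta(N).$$

*Proof.* Let $f$ have arity $n$, and write $S=\{a_1,\dots,a_r\}$.

*Sampling $\mu$.* Draw $\nu$ uniformly from $\Delta(S)$. Define $y\in S^N$ by $y_j=a_j$ for $j\le r$, and draw the other $N-r$ entries independently from $\nu$. Independently, draw $w$ uniformly from $\Delta([N])$, and set
$$\mu(a)=\sum_{j:\,y_j=a}w_j .$$
Let $c_a$ count the occurrences of $a$ among the last $N-r$ entries of $y$. Given these counts, $\mu$ has the Dirichlet distribution with parameters $(c_a+1)_{a\in S}$. This is also the conditional distribution of $\nu$ given the counts. So $\mu$ is uniform in $\Delta(S)$.

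*The first $r$ groups rarely matter.* Choose $\pi:[n]\to[N]$ with independent values distributed as $w$, and let $g=f^\pi$. Then $g$ is a random polymorphism, independent of $(\nu,y)$, whose distribution is invariant under permuting coordinates. Let $y^\circ$ be $y$ with its first $r$ entries all replaced by $a_1$. We claim that
$$\Pr[g(y)\ne g(y^\circ)]\le\delta:=(q+q^2)\,\sigma(N)^{1/(2q+1)}.\tag{3}$$

Fix $\nu$, draw $z\sim\nu^N$, and obtain $z'$ by resampling the first $r$ coordinates one at a time. By the symmetry of $g$, each step changes the value of $g$ with probability at most $\sigma(N)$. Hence $\Pr[g(z)\ne g(z')]\le q\sigma(N)$.

Suppose that $\min_{a\in S}\nu(a)\ge\beta$. With probability at least $\beta^{2q}$, the first $r$ entries of $z$ and $z'$ are $(a_1,\dots,a_r)$ and $(a_1,\dots,a_1)$ respectively. Conditioned on this event, $(z,z')$ is distributed as $(y,y^\circ)$. Together with (1), this bounds the left side of (3) by $q\sigma(N)\beta^{-2q}+q^2\beta$. Taking $\beta=\sigma(N)^{1/(2q+1)}$ proves the claim; if $\sigma(N)=0$, let $\beta\to0$.

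*From groups to noise.* Obtain $\pi'$ from $\pi$ by redrawing every value that lies in $[r]$, independently, from $w$ conditioned on $[r]$. The pairs $(w,\pi)$ and $(w,\pi')$ have the same distribution, and $y^\circ\circ\pi=y^\circ\circ\pi'$. Put $x=y\circ\pi$ and $x'=y\circ\pi'$. Applying (3) to both $\pi$ and $\pi'$ gives
$$\Pr[f(x)\ne f(x')]\le2\delta.\tag{4}$$

Now condition on $w$ and $y$. The pairs $(x_\ell,x'_\ell)$ are i.i.d. with both marginals $\mu$. Let $K$ be the operator $(K\phi)(a)=\mathbb E[\phi(x'_1)\mid x_1=a]$ on $L^2(\mu)$. It is self-adjoint and positive semidefinite, because $x_1$ and $x_1'$ are conditionally i.i.d. given $\max(\pi(1),r)$. With $w_*=\min_{j\le r}w_j$,
$$\langle\phi,(I-K)\phi\rangle=\tfrac12\,\mathbb E\big(\phi(x_1)-\phi(x_1')\big)^2=\min_{t\in\mathbb R}\sum_{j\le r}w_j(\phi(a_j)-t)^2\ge w_*\mathrm{Var}_\mu\,\phi .$$
So the eigenvalues of $K$ on mean-zero functions lie in $[0,1-w_*]$. It follows that
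$$\Pr[f(x)\ne f(x')\mid w,y]=1-\langle F,K^{\otimes n}F\rangle\ge\sum_T\big(1-(1-w_*)^{|T|}\big)\|F_T\|^2 .$$
When $w_*\ge N^{-2}$, the right side is at least $\frac12W_\mu^{>N^2}(f)$. By (1), $\Pr[w_*<N^{-2}]\le q/N$. Combining this with (4) gives $\mathbb E\,W_\mu^{>N^2}(f)\le4\delta+q/N$. ∎

### 3.2 The singleton SDP

Consider an instance with variable set $V$. For a constraint $e$, let $V_e$ be the set of distinct variables in it. Given domains $D_v\subseteq A$, consider the rational polytope whose points consist of the following data.

- A distribution $p_v$ on $D_v$ for each variable $v$.
- A distribution $p_e$, for each constraint $e$, on the assignments in $\prod_{v\in V_e}D_v$ that satisfy the strong relation of $e$. Its marginals are the $p_v$.
- A symmetric matrix $Z$ with entries in $[0,1]$, indexed by the pairs $(v,a)$ with $a\in D_v$. We require $Z_{(v,a),(v,b)}=p_v(a)\mathbf 1[a=b]$. Whenever $u,v\in V_e$, we also require $Z_{(u,a),(v,b)}=\Pr_{x\sim p_e}[x_u=a,\ x_v=b]$.

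A point of this polytope is an *$\eta$-solution* if $Z+\eta I\succeq0$. The $\eta$-solutions form a convex set.

The least eigenvalue of $Z$ is a concave function. So the ellipsoid method approximates its maximum over a rational polytope within $\eta/2$, in time polynomial in the input size and $\log(1/\eta)$ [GLS88]. For each pair $(v,a)$, we can therefore correctly assert one of the following:

- there is an $\eta$-solution with $p_v(a)=1$;
- there is no $0$-solution with $p_v(a)=1$.

**The algorithm.** Start with $D_v=A$ for all $v$. Test each $(v,a)$ with $a\in D_v$, and delete $a$ from $D_v$ if the second assertion is returned. Reject if a domain becomes empty. Accept after a full pass with no deletion.

The *exact* singleton SDP is this procedure with $\eta=0$ and exact tests. An assignment satisfying the strong constraints gives a $0$-solution in which $Z$ has rank one. Its values are never deleted, so the algorithm accepts all strongly satisfiable instances.

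### 3.3 Rounding

**Theorem 3.2.** *Suppose that $\sigma(n)\to0$ and $\inf_{f\in\mathrm{Pol}(\Gamma)}\Psi(f)=0$. Then the exact singleton SDP decides $\mathrm{PCSP}(\Gamma)$. If $\sigma(n)=O((\log n)^{-c})$ for some $c>0$, then $\mathrm{PCSP}(\Gamma)$ is in P.*

*Proof.* Let $s\ge2$ bound the number of variables and the number of constraints. Set
$$\epsilon=\frac1{64ks^2},\qquad\beta=\frac1{4q^2s}.$$
Choose $N>q$ with $\theta(N)\le\epsilon/(4s^q)$, and set
$$d=N^2,\qquad\eta=\frac{\epsilon\beta}{sd}.$$
If $\sigma(n)=O((\log n)^{-c})$, we may take $N=2^{s^{C'}}$ for a constant $C'$ depending only on $\Gamma$. Then $\log(1/\eta)$ is polynomial in $s$, and the algorithm runs in polynomial time.

Every $0$-solution is an $\eta$-solution. So for both statements it suffices to prove the following: if the domains $D_v$ are nonempty, and each $(v,a)$ with $a\in D_v$ has an $\eta$-solution $\mathcal S^{v,a}$ with $p_v(a)=1$, then the weak constraints are satisfiable.

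**Step 1: choosing a solution and a polymorphism.** Draw $\xi_v$ uniformly from $\Delta(D_v)$, independently for each $v$, and form the $\eta$-solution
$$\mathcal S=\frac1{|V|}\sum_{v\in V}\sum_{a\in D_v}\xi_v(a)\,\mathcal S^{v,a}.$$
From now on $p_v$, $p_e$ and $Z$ refer to $\mathcal S$.

The marginal $p_v$ equals $\xi_v/|V|$ plus a term independent of $\xi_v$. Given that term, $p_v$ is uniform on a copy of $\Delta(D_v)$ scaled by $1/|V|$. Hence the distribution of $p_v$ has density at most $s^{q-1}$ with respect to the uniform distribution on $\Delta(D_v)$.

Let $\alpha_0$ be the least nonzero probability appearing in any of the $\mathcal S^{v,a}$, and put $\alpha=\alpha_0\beta/s$. Let $\tau$ be given by Theorem 2.3 for $\alpha$, $\delta=1/(8s)$, degree $d$, and all $m\le k|B|$. Choose a polymorphism $f$, of arity $n$ say, with
$$\Psi(f)\le\frac{\tau}{2^{d+q}\cdot4s^q}.$$

Each of the following three conditions fails with probability at most $1/4$.

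- (a) $\xi_v(a)\ge\beta$ for all $v$ and all $a\in D_v$.
- (b) $W^{>d}_{p_v}(f)\le\epsilon$ for all $v$.
- (c) $\mathrm{Inf}_{p_v,i}(f)\le2^{-d}\tau$ for all $v$ and $i$.

For (a), this follows from (1). For (b), use Lemma 3.1, the density bound, Markov's inequality and a union bound over $v$. For (c), argue in the same way, noting that the expectation of $\max_i\mathrm{Inf}_{\mu,i}(f)$ over uniform $\mu\in\Delta(D_v)$ is at most $2^q\Psi(f)$.

Fix $\xi$ satisfying all three conditions. By (a), $p_v(a)\ge\beta/s$ for all $a\in D_v$, and every nonzero probability in every $p_e$ is at least $\alpha$.

**Step 2: the assignment.** For each $v$, choose an orthonormal basis $(\phi_{v,j})_j$ of the mean-zero functions in $L^2(p_v)$. Define
$$\Sigma_{(u,i),(v,j)}=\sum_{a,b}\phi_{u,i}(a)\,\phi_{v,j}(b)\,Z_{(u,a),(v,b)} .$$
The diagonal block of each variable is the identity. The block $\Sigma_e$ indexed by the variables of $e$ is the covariance matrix of the $\phi_{v,j}(x_v)$ under $x\sim p_e$.

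Every function $\phi$ on $D_v$ satisfies $\sum_a\phi(a)^2\le(s/\beta)\,\mathbb E_{p_v}\phi^2$. So $Z\succeq-\eta I$ implies $\Sigma\succeq-\eta'I$, where $\eta'=\eta s/\beta=\epsilon/d$.

Let $G_1,\dots,G_n$ be independent centered Gaussian vectors with covariance $(\Sigma+\eta'I)/(1+\eta')$. Let $G^v$ be the collection of their entries that belong to $v$.

Decompose $F$ under $p_v^n$, and write $\sum_{|T|\le d}F_T$ as a polynomial $P_v$ in the quantities $\phi_{v,j}(x_\ell)$. It takes values in $\mathbb R^B$, has degree at most $d$, and is affine in the block of each $\ell\in[n]$. Assign to $v$ the index $b\in B$ of a largest entry of $P_v(G^v)$.

**Step 3: each constraint rarely fails.** Fix a constraint $e$. Encode each assignment $V_e\to B$ by its indicator vector in $\mathbb R^{V_e\times B}$. Let $\psi$ be the Euclidean distance to the set of encodings that satisfy the weak relation of $e$. Write $P=(P_v)_{v\in V_e}$.

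Draw $n$ independent assignments from $p_e$, and let $X$ be the resulting values of the functions $\phi_{v,j}$. Applying $f$ to these assignments satisfies the weak relation. So (b) gives
$$\mathbb E\,\psi(P(X))\le\Big(\sum_{v\in V_e}W_{p_v}^{>d}(f)\Big)^{1/2}\le\sqrt{k\epsilon}=\frac1{8s}.$$

By (c), $\sum_{T\ni i,\,|T|\le d}\|F_T\|^2\le\tau$ for every $i$, under each $p_v$. Theorem 2.3 therefore applies. If $Y_1,\dots,Y_n$ are independent Gaussians with covariance $\Sigma_e$, it gives $\mathbb E\,\psi(P(Y))\le2/(8s)$.

Put $\rho=(1+\eta')^{-1/2}$. On the variables of $e$, we can realize $G$ as $\rho Y+\sqrt{1-\rho^2}\,Y'$, where $Y'$ is standard Gaussian and independent of $Y$. For each $v\in V_e$, the collections $G^v$ and $Y^v$ are then $\rho$-correlated standard Gaussians. Hence
$$\mathbb E\|P_v(G^v)-P_v(Y^v)\|^2=2\sum_{|T|\le d}(1-\rho^{|T|})\|F_T\|^2\le2d(1-\rho)\le d\eta'=\epsilon .$$
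Since $\psi$ is 1-Lipschitz, we obtain $\mathbb E\,\psi(P(G))\le3/(8s)$.

If $\psi(P(G))<1/2$, then the largest entries of the vectors $P_v(G^v)$ recover a nearest encoding, and $e$ is weakly satisfied. By Markov's inequality, $e$ fails with probability at most $3/(4s)$. There are at most $s$ constraints, so with positive probability all of them are weakly satisfied. ∎

**Corollary 3.3.** *Suppose that $\sigma(n)=O((\log n)^{-c})$ for some $c>0$. Suppose also that for every $m$, some polymorphism is invariant under a group of coordinate permutations all of whose orbits have size at least $m$. Then $\mathrm{PCSP}(\Gamma)$ is in P.*

*Proof.* Noisy influences are constant on orbits and sum to at most $1$. So such a polymorphism has $\Psi\le1/m$. ∎

In particular, cyclic polymorphisms of unbounded arity suffice.

## 4 Hardness Assuming the Rich 2-to-1 Conjecture

### 4.1 Influence under a random 2-to-1 minor

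A map $\pi:[2n]\to[n]$ is *2-to-1* if every element of $[n]$ has exactly two preimages.

Fix a distribution $\mu$ on $A$. Sample a triple $(a,a',t)$ as follows. Draw $a\sim\mu$ and a uniform sign $t$. If $t=+1$, set $a'=a$; otherwise draw $a'\sim\mu$ independently. Let $\nu$ be the distribution of this triple and $\Omega$ its support.

A word $\omega\in\Omega^m$ consists of two inputs $x,x'\in A^m$ and signs $t_1,\dots,t_m$. For an $m$-ary function $f$, put
$$H_f(\omega)=\mathbf 1[f(x)=f(x')].$$
Applying (2) with $U=\{j:t_j=+1\}$ gives
$$\mathbb E_{\omega\sim\nu^m}[H_f(\omega)\,t_i]=\tfrac12\,\mathrm{Inf}_{\mu,i}(f).\tag{5}$$

The *type* of $\omega$ is its vector $\kappa$ of letter counts. Let $Q_m(\kappa)$ be the probability of type $\kappa$ under $\nu^m$. The average sign $\bar t=\frac1m\sum_jt_j$ is determined by the type. Define
$$c_f(\kappa,i)=\mathbb E\big[H_f(\omega)(t_i-\bar t)\ \big|\ \omega\text{ has type }\kappa\big],\qquad J_i(f)=\sum_\kappa Q_m(\kappa)\,|c_f(\kappa,i)| .$$

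**Lemma 4.1.** *For every $f$, we have $J_i(f)\le1$ for all $i$, and $\sum_iJ_i(f)^2\le2$.*

*Proof.* If $m=1$, then $J_1(f)=0$, so assume $m\ge2$. Given the type, the variables $t_i-\bar t$ are exchangeable, sum to zero, and have mean zero and variance at most $1$. Thus $|c_f(\kappa,i)|\le1$. Their covariance matrix has operator norm at most $m/(m-1)\le2$. As $0\le H_f\le1$, it follows that $\sum_ic_f(\kappa,i)^2\le2$. Average over $\kappa$ and apply Jensen's inequality. ∎

We next compare the type of a word whose letters are all doubled with the type of a word of independent letters.

**Lemma 4.2.** *Suppose that every nonzero probability in $\mu$ is at least $\beta$. There is $C_0=C_0(q,\beta)$ such that $Q_{2n}(2\kappa)\le C_0\,Q_n(\kappa)$ for all $n\ge1$ and all types $\kappa$ of length $n$.*

*Proof.* Let $r=|\Omega|\le q+q^2$. Every letter has probability at least $\beta^2/2$. Expanding the multinomial probabilities gives
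$$Q_{2n}(2\kappa)=Q_n(\kappa)^2\,\binom{2n}{n}\Big/\prod_{j\in\Omega}\binom{2\kappa_j}{\kappa_j}.$$
For every integer $h\ge0$,
$$\frac{4^h}{2\sqrt{h+1}}\le\binom{2h}{h}\le\frac{4^h}{\sqrt{h+1}}.$$
So the ratio of binomial coefficients above is at most $2^r(n+1)^{(r-1)/2}$.

Writing the multinomial distribution in terms of Poisson variables,
$$Q_n(\kappa)=\frac{\prod_j\Pr[\mathrm{Poi}(n\nu(j))=\kappa_j]}{\Pr[\mathrm{Poi}(n)=n]}\le e\sqrt n\,\prod_j(n\nu(j))^{-1/2}=O_{q,\beta}\big(n^{-(r-1)/2}\big).$$
Apply this bound to one of the two factors $Q_n(\kappa)$. ∎

**Lemma 4.3.** *Suppose that $\sigma(n)\to0$. For all $\lambda,\beta\in(0,1)$ there are $\gamma>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let every nonzero probability in $\mu$ be at least $\beta$. If $f\in\mathrm{Pol}(\Gamma)$ has arity $2n$ and $\mathrm{Inf}_{\mu,i}(f)\ge\lambda$, then*
$$\mathbb E_\pi\big[J_{\pi(i)}(f^\pi)\big]\ge\gamma,$$
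*where $\pi:[2n]\to[n]$ is a uniformly random 2-to-1 map.*

*Proof.* Put $r=|\Omega|$ and $\lambda'=2^{-(q+q^2)}\lambda$. Choose $h$ with $(1-\beta^2)^h\le\lambda'/4$, and assume $2n>h$.

*Passing to even types.* Draw $\omega\sim\nu^{2n}$ and a uniformly random $h$-element set $U\subseteq[2n]\setminus\{i\}$. Obtain $\omega'$ by resampling the letters in $U$. Let $\mathcal E$ be the event that all letter counts of $\omega'$ are even.

For $\Omega'\subseteq\Omega$, let $m(\Omega')$ be the number of positions outside $U$ at which $\omega$ has a letter in $\Omega'$. Expanding the indicator of $\mathcal E$ in characters gives
$$\Pr[\mathcal E\mid\omega,U]=2^{-r}\sum_{\Omega'\subseteq\Omega}(-1)^{m(\Omega')}\big(1-2\nu(\Omega')\big)^h .$$
The terms $\Omega'=\emptyset$ and $\Omega'=\Omega$ both equal $1$, since $2n$ is even. Every other term has absolute value at most $(1-\beta^2)^h$. So this conditional probability is within $\lambda'/4$ of $2^{1-r}$. By (5),
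$$\mathbb E[H_f(\omega)\,t_i\,\mathbf 1_{\mathcal E}]\ge2^{-r}\lambda-\lambda'/4\ge3\lambda'/4 .$$

Each of the two inputs in $\omega$ is distributed as $\mu^{2n}$, and passing to $\omega'$ resamples it on $U$. Resampling one coordinate at a time shows that
$$\Pr[H_f(\omega)\ne H_f(\omega')]\le2h\cdot\frac{\mathrm{as}_\mu(f)}{2n-1}\le4h\,\sigma(2n).$$
The sign $t_i$ is the same in $\omega$ and $\omega'$. The average sign $\bar t$ of $\omega'$ satisfies $\mathbb E|\bar t|\le(2n)^{-1/2}$.

Choose $n_0$ so that $4h\,\sigma(2n)+(2n)^{-1/2}\le\lambda'/4$ for all $n\ge n_0$. Then
$$\sum_\kappa Q_{2n}(2\kappa)\,c_f(2\kappa,i)=\mathbb E\big[H_f(\omega')(t_i-\bar t)\mathbf 1_{\mathcal E}\big]\ge\lambda'/2,\tag{6}$$
where $\kappa$ ranges over the types of length $n$.

*Taking the minor.* Let $\zeta$ be a uniformly random word of type $\kappa$, independent of $\pi$. Then $\zeta\circ\pi$ is a uniformly random word of type $2\kappa$. It has the same average sign as $\zeta$, and its $i$th sign is the $\pi(i)$th sign of $\zeta$. Also $H_f(\zeta\circ\pi)=H_{f^\pi}(\zeta)$. Therefore
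$$c_f(2\kappa,i)=\mathbb E_\pi\big[c_{f^\pi}(\kappa,\pi(i))\big].$$
By the triangle inequality, Lemma 4.2 and (6),
$$\mathbb E_\pi\big[J_{\pi(i)}(f^\pi)\big]\ge\sum_\kappa Q_n(\kappa)\,|c_f(2\kappa,i)|\ge\frac{\lambda'}{2C_0}=:\gamma .\qquad∎$$

### 4.2 Reduction

A *2-to-1 game* is a bipartite graph $(L\cup R,E)$ with a 2-to-1 map $\pi_e:[2n]\to[n]$ on each edge. A labeling $\ell$ gives the vertices of $L$ labels in $[2n]$ and those of $R$ labels in $[n]$. It satisfies $e=(u,v)$ if $\pi_e(\ell(u))=\ell(v)$. The *value* of the game is the largest fraction of edges that one labeling satisfies.

The game is *rich* if, for every $u\in L$, the map on a random edge at $u$ is a uniformly random 2-to-1 map.

**Conjecture 4.4** (Rich 2-to-1 Conjecture [BKM21]). *For every $\epsilon>0$ there is $n$ such that it is NP-hard to distinguish rich games of value $1$ from rich games of value at most $\epsilon$, on the label sets $[2n]$ and $[n]$.*

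This is the formulation in [BGS23]. The original asks only that the induced pairing of $[2n]$ be uniform. Our proof works for that version too, since $J_{\pi(i)}(f^\pi)$ depends on $\pi$ only through the pairing.

**Theorem 4.5.** *Assume Conjecture 4.4. If $\sigma(n)\to0$ and there is $\lambda>0$ with $\Psi(f)\ge\lambda$ for every $f\in\mathrm{Pol}(\Gamma)$, then $\mathrm{PCSP}(\Gamma)$ is NP-hard.*

*Proof.* Put $\beta=\lambda/(2q^2)$, and take $\gamma,n_0$ from Lemma 4.3 for the parameters $\lambda/4$ and $\beta$. Apply the conjecture with some $\epsilon<\min(1/n_0,\ \lambda\gamma^3/64)$.

We use the standard long code reduction [BBKO21, BGS23]. Create a variable $(u,x)$ for each $u\in L$ and $x\in A^{2n}$, and a variable $(v,y)$ for each $v\in R$ and $y\in A^n$. On the variables of each vertex, impose all the constraints stating that their values form a polymorphism. For each edge $e=(u,v)$ and each $y\in A^n$, identify $(v,y)$ with $(u,y\circ\pi_e)$. As $n$ is constant, this takes polynomial time.

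**Completeness.** If $\ell$ satisfies every edge, assign $x_{\ell(w)}$ to each variable $(w,x)$. This respects the identifications and satisfies all the strong constraints.

**Soundness.** An assignment satisfying the weak constraints gives a polymorphism $f_w$ at each vertex $w$, with $f_v=f_u^{\pi_e}$ on each edge $e=(u,v)$. We show that the game then has value greater than $\epsilon$. A random labeling satisfies a $1/n$ fraction of the edges in expectation, so we may assume $n\ge n_0$.

Let $u$ be the left endpoint of a random edge. For the random $\mu$ of Definition 2.2, we have $\mathbb E_\mu\mathbb E_u\max_i\mathrm{Inf}_{\mu,i}(f_u)\ge\lambda$. By (1), the probability that $\mu$ has a nonzero entry below $\beta$ is at most $\lambda/2$. We can therefore fix a $\mu$ with no such entry for which
$$\mathbb E_u\max_i\mathrm{Inf}_{\mu,i}(f_u)\ge\lambda/2 .$$
Call $u$ *good* if its maximum is at least $\lambda/4$. Then $u$ is good with probability at least $\lambda/4$.

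Label each $u\in L$ by a coordinate $\ell(u)$ of largest influence. For $v\in R$, let
$$S(v)=\{j\in[n]:J_j(f_v)\ge\gamma/2\}.$$
Lemma 4.1 gives $|S(v)|\le8/\gamma^2$. Label $v$ by a uniformly random element of $S(v)$, or arbitrarily if $S(v)$ is empty.

Let $u$ be good. By richness, Lemma 4.3 and the bound $J_j\le1$, at least a $\gamma/2$ fraction of the edges $e=(u,v)$ at $u$ have $\pi_e(\ell(u))\in S(v)$. So the expected fraction of satisfied edges is at least
$$\frac\lambda4\cdot\frac\gamma2\cdot\frac{\gamma^2}8=\frac{\lambda\gamma^3}{64}>\epsilon .\qquad∎$$

Theorems 3.2 and 4.5 together prove Theorem 1.1.

## 5 Templates of low sensitivity

For $a,b\in A^n$, define $f_{a,b}:\{0,1\}^n\to B$ by giving $f$ the input $a_i$ or $b_i$ in coordinate $i$, according to the $i$th bit. For a function $g$ on the Boolean cube, let $I(g)$ be the sum over $i$ of the probability that flipping bit $i$ of a uniform input changes $g$.

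**Lemma 5.1.** *For all $f$ and $\mu$, we have $\mathrm{as}_\mu(f)\le\max_{a,b}I(f_{a,b})$.*

*Proof.* Draw $a,b\sim\mu^n$ independently, together with uniform bits. The selected input is distributed as $\mu^n$, and flipping a bit resamples the corresponding coordinate. Hence $\mathrm{as}_\mu(f)=\mathbb E\,I(f_{a,b})$. ∎

*Proof of Corollary 1.2.* If $g$ is a function of $g_1,\dots,g_t$, then $I(g)\le\sum_jI(g_j)$. We bound $I(f_{a,b})$ in each case.

1. A Boolean function is *unate* if it becomes monotone after negating some inputs. If $f$ is unate, then so is $f_{a,b}$, and unate functions have $I\le\sqrt n$ [O'D14, Chapter 2].
2. The function $f_{a,b}$ is a function of boundedly many polynomial threshold functions of some bounded degree $d$. Each of these has $I=O_d(n^{1-c_d})$ for some $c_d>0$ [DHK+10].
3. Every polymorphism is order-preserving. After negating some bits, we may assume $a_i\le_Ab_i$ for all $i$. Then $f_{a,b}$ is determined by the $|B|$ monotone functions $\mathbf 1[z\le_Bf_{a,b}]$ for $z\in B$. So $I(f_{a,b})\le|B|\sqrt n$.

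In each case Lemma 5.1 verifies the hypothesis of Theorem 1.1. ∎

Finally, we show that the symmetric minors used in [BGS23] are not available in general. The permutation below is the example from [BGWŽ20] on which BLP+Affine fails. We add predicates that force low sensitivity.

**Theorem 5.2.** *There is a template on five elements with $\sigma(n)\le5/\sqrt n$ and $\inf_f\Psi(f)=0$ that BLP+Affine does not solve.*

*Proof.* Let $A=B=\{1,\dots,5\}$, and let $\varphi$ be the permutation $(1\,2)(3\,4\,5)$. The template contains the graph of $\varphi$ as both a strong and a weak relation. For each ordered pair $a\ne b$, it also contains
$$R_{a,b}=\{(z,z):z\in A\}\cup\{(a,b)\},\qquad R'_{a,b}=\{(z,z'):z=z'\text{ or }z=a\text{ or }z'=b\}.$$
In words, when votes move from $a$ to $b$, the winner can change only if it was $a$ or becomes $b$.

*Sensitivity.* Let $f$ be a polymorphism and $z\in A$. Changing a coordinate to $z$ cannot decrease $\mathbf 1[f=z]$. So in any restriction $f_{a,b}$ with $a,b\in A^n$, this indicator is unate in the coordinates $i$ with $z\in\{a_i,b_i\}$. Fixing the other coordinates shows that these contribute at most $\sqrt n$ to its total influence.

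Whenever flipping bit $i$ changes $f_{a,b}$, it changes the indicator of $a_i$ or of $b_i$. Thus $I(f_{a,b})\le5\sqrt n$, and Lemma 5.1 applies.

*Influences.* Let $f_n$ be plurality with weights $1+2^{-i}$ for $i\in[n]$. Distinct sets of coordinates have distinct total weights, so the winner is unique. The function $f_n$ commutes with $\varphi$ and preserves every pair $(R_{a,b},R'_{a,b})$.

Resampling a coordinate can change the winner only if two letters in the support of $\mu$ have counts within $4$ of each other. For each fixed $\mu$, the probability of this tends to $0$. By dominated convergence, $\Psi(f_n)\to0$.

*Symmetry.* If BLP+Affine solves a template, then for every $m$ the template has a polymorphism of arity $2m+1$ that is symmetric within two blocks of sizes $m$ and $m+1$ [BGWŽ20]. For $m=2$, such a polymorphism would satisfy
$$\varphi\big(f(1,2;3,4,5)\big)=f(2,1;4,5,3)=f(1,2;3,4,5).$$
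This is impossible, since $\varphi$ has no fixed point. ∎

## References

- **[AGH17]** P. Austrin, V. Guruswami, J. Håstad. (2+ε)-Sat is NP-hard. *SIAM J. Comput.*, 2017.
- **[BBKO21]** L. Barto, J. Bulín, A. Krokhin, J. Opršal. Algebraic approach to promise constraint satisfaction. *J. ACM*, 2021.
- **[BG19]** J. Brakensiek, V. Guruswami. An algorithmic blend of LPs and ring equations for promise CSPs. *SODA*, 2019.
- **[BG21]** J. Brakensiek, V. Guruswami. Promise constraint satisfaction: algebraic structure and a symmetric Boolean dichotomy. *SIAM J. Comput.*, 2021.
- **[BGS23]** J. Brakensiek, V. Guruswami, S. Sandeep. Conditional dichotomy of Boolean ordered promise CSPs. *TheoretiCS*, 2023.
- **[BGS23b]** J. Brakensiek, V. Guruswami, S. Sandeep. SDPs and robust satisfiability of promise CSP. *STOC*, 2023.
- **[BGWŽ20]** J. Brakensiek, V. Guruswami, M. Wrochna, S. Živný. The power of the combined basic LP and affine relaxation for promise CSPs. *SIAM J. Comput.*, 2020.
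- **[BK24]** D. Banakh, M. Kozik. Injective hardness condition for PCSPs. *LICS*, 2024.
- **[BKLM21]** M. Braverman, S. Khot, N. Lifshitz, D. Minzer. An invariance principle for the multi-slice, with applications. *FOCS*, 2021.
- **[BKM21]** M. Braverman, S. Khot, D. Minzer. On rich 2-to-1 games. *ITCS*, 2021.
- **[BM26]** D. Banakh, K. Michno. Boolean PCSPs through the lens of Fourier analysis. arXiv:2604.22742.
- **[BR16]** J. Brown-Cohen, P. Raghavendra. Correlation decay and tractability of CSPs. *ICALP*, 2016.
- **[Bul17]** A. Bulatov. A dichotomy theorem for nonuniform CSPs. *FOCS*, 2017.
- **[CŽ23]** L. Ciardo, S. Živný. CLAP: a new algorithm for promise CSPs. *SIAM J. Comput.*, 2023.
- **[DHK+10]** I. Diakonikolas, P. Harsha, A. Klivans, R. Meka, P. Raghavendra, R. Servedio, L.-Y. Tan. Bounding the average sensitivity and noise sensitivity of polynomial threshold functions. *STOC*, 2010.
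- **[FKOS19]** M. Ficak, M. Kozik, M. Olšák, S. Stankiewicz. Dichotomy for symmetric Boolean PCSPs. *ICALP*, 2019.
- **[FMW26]** Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
- **[GLS88]** M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
- **[IM12]** M. Isaksson, E. Mossel. Maximally stable Gaussian partitions with discrete applications. *Israel J. Math.*, 2012.
- **[Mic25]** K. Michno. On Boolean PCSPs with polynomial threshold polymorphisms. arXiv:2509.26248.
- **[MOO10]** E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.*, 2010.
- **[O'D14]** R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
- **[Ope26]** OpenAI. Perfect completeness for 2-to-1 games. Preprint, github.com/openai/math, 2026.
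- **[Per04]** Y. Peres. Noise stability of weighted majority. arXiv:math/0412377.
- **[Rag08]** P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? *STOC*, 2008.
- **[Sch78]** T. Schaefer. The complexity of satisfiability problems. *STOC*, 1978.
- **[Zhu20]** D. Zhuk. A proof of the CSP dichotomy conjecture. *J. ACM*, 2020.
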